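# The Diederich–Fornæss index, Stein neighbourhood bases and a nonlinear eigenvalue on the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be a smooth bounded pseudoconvex domain. We prove that its Diederich–Fornæss index equals one if and only if its Steinness index equals one. We also show that $\overline\Omega$ has a Stein neighbourhood basis as soon as the Diederich–Fornæss index is at least $1-\frac1{25n}$. Nothing is assumed about the Levi form or the set of weakly pseudoconvex points. Both indices are determined by the sign of a nonlinear eigenvalue attached to a differential inclusion on the boundary. We construct continuous viscosity solutions of this inclusion from a degenerate Monge–Ampère equation in $\mathbb C^{2n}$, and then pass to smooth solutions. Applications to holomorphic approximation and to the $\bar\partial$-Neumann problem are given.

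**Contents.** 1. Introduction. 2. From viscosity solutions to smooth solutions. 3. Proof of Theorem 1.4. 4. Proofs of Theorem 1.1 and the applications. Appendix A. A characterisation of the two indices.

## 1. Introduction

### 1.1. Main results

Throughout, $\Omega\subset\mathbb C^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary $M$. Defining functions are smooth, and psh stands for plurisubharmonic.

Diederich & Fornæss [DF1] showed that $\Omega$ has a defining function $\rho$ for which $-(-\rho)^\eta$ is psh for some $\eta>0$. The *Diederich–Fornæss index* is
$$DF(\Omega)=\sup\{\eta\in(0,1): -(-\rho)^\eta\text{ is psh in }\Omega\text{ near }M\text{ for some }\rho\}.$$
Requiring strict plurisubharmonicity on all of $\Omega$ gives the same number, see [Ha].

From the outside, the situation is different. The closure of the worm domain [DF2] may fail to have a *Stein neighbourhood basis*, that is, a basis of pseudoconvex neighbourhoods. The exterior counterpart of $DF(\Omega)$ is the *Steinness index* of Yum [Y1],
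$$S(\Omega)=\inf\{\eta>1:\rho^\eta\text{ is strictly psh outside }\overline\Omega\text{ near }M\text{ for some }\rho\},$$
with $\inf\emptyset=\infty$. If $S(\Omega)<\infty$, then for a suitable $\rho$ the sets $\{\rho<\varepsilon\}$ form a basis of strictly pseudoconvex neighbourhoods of $\overline\Omega$.

We are concerned with the question of whether the interior condition $DF(\Omega)=1$ forces the existence of a Stein neighbourhood basis, and whether it is equivalent to $S(\Omega)=1$.

**Theorem 1.1.** *Let $\Omega\subset\mathbb C^n$ be a smooth bounded pseudoconvex domain.*

1. *$DF(\Omega)=1$ if and only if $S(\Omega)=1$.*
2. *If $DF(\Omega)\ge1-\frac1{25n}$, then*
$$S(\Omega)\le 1+64n\,\big(1-DF(\Omega)\big).$$
*In particular, $\overline\Omega$ has a basis of strictly pseudoconvex neighbourhoods.*

The closest earlier result is due to Abdulsahib & Harrington [AH]. They showed that index one implies a Stein neighbourhood basis for Hartogs domains in $\mathbb C^2$, under hypotheses on the set of weakly pseudoconvex points. On worm domains, Yum [Y1], using Liu's computation of the index [L], showed that a Stein neighbourhood basis exists exactly when $DF>\frac12$, and that then $1/DF+1/S=2$. Fornæss & Herbig [FH] proved that both indices equal one if some defining function is psh on $M$. For other sufficient conditions for a Stein neighbourhood basis see [BF, Si], and for the two indices on abstract CR manifolds see [AY]. To our knowledge, neither implication in the first statement was known for general domains, even in $\mathbb C^2$.

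**Remark 1.2.** We do not determine the optimal threshold in the second statement. The worm domains show that it is at least $\frac12$.

Theorem 1.1 follows from a statement about a nonlinear eigenvalue. Subscripts denote complex derivatives and repeated indices are summed. For a constant vector $Z$ we write
$$Zf=f_jZ^j,\qquad \bar Zf=f_{\bar j}\overline{Z^j},\qquad \mathcal Hf(Z)=f_{j\bar k}Z^j\overline{Z^k}.$$
Fix a defining function $\rho$, and put $|\partial\rho|^2=\sum|\rho_j|^2$ and $N^j=\rho_{\bar j}/|\partial\rho|^2$. For $L\in T^{1,0}_pM$ set
$$a(L)=\rho_{j\bar k}L^j\overline{N^k},\qquad b(L)=\operatorname{Re}\big(\rho_{jk\bar l}N^jL^k\overline{L^l}-\overline{a(L)}\,\rho_{jk}N^jL^k\big).$$
Thus $a$ is the $(1,0)$-part of the D'Angelo form. Let $\mathcal N_p\subset T^{1,0}_pM$ be the kernel of the Levi form, and let $\mathcal N$ be the compact set of pairs $(p,L)$ with $L\in\mathcal N_p$ and $|L|=1$. For real $\kappa\ne0$ define
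$$B_\kappa[h](p,L)=\mathcal Hh(L)+\kappa b(L)+|Lh+\kappa a(L)|^2,\qquad \Lambda(\kappa)=\inf_{h\in C^\infty(\mathbb C^n,\mathbb R)}\ \max_{\mathcal N}B_\kappa[h],$$
with $\Lambda=-\infty$ if $\mathcal N$ is empty. We will see that $\Lambda$ does not depend on $\rho$. For $\sigma\in\{+1,-1\}$ let
$$\kappa_\sigma=\sup\{\kappa>0:\Lambda(\sigma\kappa)<0\}\in(0,\infty].$$

The next result is due to Liu [L] and Yum [Y2]. A proof in our normalisation is included in Appendix A.

**Proposition 1.3.** *One has $DF(\Omega)=\kappa_+/(\kappa_++1)$. Moreover $S(\Omega)=\kappa_-/(\kappa_--1)$ if $\kappa_->1$, and $S(\Omega)=\infty$ otherwise. Both quotients are read as $1$ at $\infty$.*

The inequalities defining $\kappa_+$ and $\kappa_-$ ask for opposite signs of $b$, so a solution of one gives no evident candidate for the other. Nevertheless, the following holds.

**Theorem 1.4.** *Let $\sigma\in\{+1,-1\}$ and suppose $\kappa_\sigma>20n$. Then*
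$$\kappa_{-\sigma}\ \ge\ DF(\Omega)\Big(\frac{\kappa_\sigma}{10n}-1\Big).$$

The formulation in terms of an eigenvalue and viscosity solutions follows work of Duncan & Nguyen [DN] in conformal geometry. They relate a differential inclusion for the Schouten tensor to a nonlinear eigenvalue problem. They show that a merely continuous viscosity solution yields a smooth strict solution once a parameter is slightly relaxed, by comparing it with a solution of a degenerate equation. The operator $B_\kappa$ has the same shape as the Schouten tensor of a conformal metric: a Hessian, a quadratic gradient term and a background curvature. Here too, we only have to produce a continuous viscosity solution. Since $B_\kappa$ is degenerate, the smoothing is done by convolution rather than by elliptic regularity.

To produce that solution we work with pairs $(z,v)\in\Omega\times\mathbb C^n$. Roughly speaking, $\Lambda(\kappa)<0$ corresponds to a negative psh function that is homogeneous of degree $\kappa$ in $v$, for $v$ in a thin inward cone. We need to reverse the sign of the degree. For this we solve a homogeneous Monge–Ampère equation and estimate the solution by an inequality of Błocki [B1]. The use of this inequality to exchange the roles of two points goes back to estimates for the pluricomplex Green function by Herbort [He] and Błocki [B2]; see also Chen [Ch]. The open set on which we solve the equation need not be pseudoconvex. We deal with this by estimating only the amount by which the solution falls below a Diederich–Fornæss exhaustion.

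### 1.2. Applications

The first application combines Theorem 1.1 with an approximation argument that goes back to Čirka [Či].

**Corollary 1.5.** *If $DF(\Omega)\ge1-\frac1{25n}$, then every function in $C^\infty(\overline\Omega)$ that is holomorphic in $\Omega$ is a limit in $C^\infty(\overline\Omega)$ of functions holomorphic near $\overline\Omega$.*

The second gives an exterior criterion for global regularity.

**Corollary 1.6.** *If $\Omega\subset\mathbb C^2$ and $S(\Omega)=1$, then the Bergman projection and the $\bar\partial$-Neumann operator on $(0,1)$-forms are continuous in all Sobolev norms of nonnegative order.*

Section 2 contains the passage from viscosity solutions to smooth solutions, together with the identities that link $a$ and $b$ to functions of $(z,v)$. Theorem 1.4 is proved in Section 3, and the remaining statements are deduced in Section 4.

## 2. From viscosity solutions to smooth solutions

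### 2.1. Preliminary identities

For $z$ near $M$ and $v\in\mathbb C^n$ put $w(z,v)=-\rho_j(z)v^j$. Where $w\neq0$, define real functions $t,s,\chi$ by
$$\log w=t+is,\qquad \chi=\log|\partial\rho(z)|^2+\log|v|^2-2t\ \ge0 .$$
Under a dilation $v\mapsto cv$ with $c>0$, the functions $s$ and $\chi$ are unchanged and $t$ increases by $\log c$. We call $Z=(L,Y)\in\mathcal N_p\times\mathbb C^n$ a *null direction* at $(p,v)$.

**Lemma 2.1.** *Let $p\in M$ and $w(p,v)\neq0$. For each null direction $Z=(L,Y)$,*
$$\mathcal Ht(Z)=b(L),\qquad \mathcal Hs(Z)=0,\qquad Zt=a(L)+i\,Zs.\tag{2.1}$$
*If $|L|=1$ and*
$$Y=Y(p,v,L):=a(L)v-(\rho_{jk}v^jL^k)N,\tag{2.2}$$
*then $Zs=0$ and $|Z\chi|+|\mathcal H\chi(Z)|\le C_0$, where $C_0$ depends only on $\rho$.*

*Proof.* Write $a=a(L)$ and $b=b(L)$. The covector $\rho_{j\bar k}\overline{L^k}$ annihilates $T^{1,0}_pM$, so
$$\rho_{j\bar k}\overline{L^k}=\bar a\rho_j.\tag{2.3}$$
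We claim that
$$\rho_{jk\bar l}L^k\overline{L^l}-\bar a\rho_{jk}L^k=b\rho_j.\tag{2.4}$$

Let $\xi\in\mathbb C^n$ satisfy $\operatorname{Re}\rho_j\xi^j=0$. Move $p$ in $M$ with velocity $\xi$, and extend $L$ along this curve as a section of $T^{1,0}M$. Differentiating $\rho_kL^k=0$ and using (2.3) gives
$$\rho_k\dot L^k=-\rho_{jk}\xi^jL^k-a\,\overline{\rho_j\xi^j}.$$
The function $\mathcal H\rho(L)$ is nonnegative along the curve and vanishes at $p$, so its derivative there is zero. By (2.3), this says
$$0=\operatorname{Re}\big(\rho_{jk\bar l}\xi^jL^k\overline{L^l}+\bar a\rho_k\dot L^k\big)=\operatorname{Re}\big[(\rho_{jk\bar l}L^k\overline{L^l}-\bar a\rho_{jk}L^k)\xi^j\big].$$
Hence the left side of (2.4) is a real multiple of $\rho_j$. Contracting with $N^j$ identifies the multiple as $b$.

By (2.3) and (2.4), $\bar Zw=\bar aw$ and $\mathcal Hw(Z)=bw+\bar a\,Zw$. Therefore
$$\bar Z\log w=\bar a,\qquad \mathcal H(\log w)(Z)=b,\tag{2.5}$$
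which is (2.1). For the choice (2.2) we have $Zw=aw$, so $Zs=0$ and $Zt=a$. Since $|Y|\le C|v|$, the bounds on $\chi$ follow from its definition. ∎

If $\rho$ is replaced by $e^g\rho$, then $\log w$ changes by $g$ plus a smooth multiple of $\rho$. In null directions, such a multiple has vanishing first derivatives and Levi form. By (2.5), on $\mathcal N$ the quantities $a$ and $b$ become $a+Lg$ and $b+\mathcal Hg(L)$. Thus $B_\kappa[h]$ becomes $B_\kappa[h+\kappa g]$. It follows that $\Lambda$ is independent of $\rho$, and that
$$\Lambda(\kappa)<0\iff \kappa\,(b+\kappa|a|^2)<0\text{ on }\mathcal N\text{ for some defining function}.\tag{2.6}$$

### 2.2. Relaxation and smoothing

For $(p,L)\in\mathcal N$ and a real $C^2$ function $f$ near $0\in\mathbb C$, write
$$B_\kappa(f;p,L)=f_{\zeta\bar\zeta}(0)+\kappa b(L)+|f_\zeta(0)+\kappa a(L)|^2 .$$
The following lemma turns a small loss in $\kappa$ into a strict inequality.

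**Lemma 2.2.** *For each $\theta\in(0,1)$ there is $\mu=\mu(\theta,\Omega)>0$ with the following property. Suppose $(p,L)\in\mathcal N$, $x\in\mathbb C$, $|x|\le\mu/4$ and*
$$f_{\zeta\bar\zeta}(0)+\kappa b(L)+|f_\zeta(0)+\kappa a(L)+x|^2\le\mu/4 .$$
*Then $g(\zeta)=\theta f(\zeta)-\mu|p+\zeta L|^2$ satisfies $B_{\theta\kappa}(g;p,L)\le-\mu/2$.*

*Proof.* Let $D=f_\zeta(0)+\kappa a(L)+x$. Then $g_\zeta(0)+\theta\kappa a(L)=\theta D+y$ with $|y|\le C\mu$. By convexity, $|\theta D+y|^2\le\theta|D|^2+|y|^2/(1-\theta)$. Hence
$$B_{\theta\kappa}(g;p,L)\le\frac\mu4-\mu+\frac{C^2\mu^2}{1-\theta},$$
and it suffices to take $\mu$ small. ∎

In particular, if $B_\kappa[h]\le0$ on $\mathcal N$ for a smooth $h$, then $\Lambda(\theta\kappa)<0$ for all $\theta\in(0,1)$. So $\Lambda(\sigma\kappa)<0$ whenever $0<\kappa<\kappa_\sigma$. Taking $f=0$ and $|\kappa|$ small shows that $\kappa_\pm>0$.

**Definition 2.3.** Let $h$ be continuous near $M$. We say that $B_\kappa[h]\le c$ *in the viscosity sense* if there is $r_0>0$ with the following property. Whenever $(p,L)\in\mathcal N$, $|p'-p|<r_0$, and a $C^2$ function $f$ touches $\zeta\mapsto h(p'+\zeta L)$ from below at $0$, one has $B_\kappa(f;p,L)\le c$.

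To verify this condition, it is enough to find for each such $(p,L,p')$ one function $f$ that touches from above and satisfies $B_\kappa(f;p,L)\le c$.

**Proposition 2.4.** *If $B_\kappa[h]\le c$ in the viscosity sense for some continuous $h$, then $\Lambda(\kappa)\le c$.*

*Proof.* Put $H=e^h$. Fix $(p,L)\in\mathcal N$, and regard $a=a(L)$ and $b=b(L)$ as constants. For $|p'-p|<r_0/2$ consider
$$\Phi(\zeta)=e^{2\kappa\operatorname{Re}(a\zeta)}H(p'+\zeta L),\qquad|\zeta|<r_0/2 .$$
Definition 2.3 says that $\Phi_{\zeta\bar\zeta}\le(c-\kappa b)\Phi$ in the viscosity sense. The right side is continuous and the operator is the Laplacian, so the inequality also holds in the sense of distributions.

The inequality is linear in $H$, with coefficients independent of $p'$. It therefore persists, for $p'=p$, when $H$ is replaced by its convolution $\tilde H$ with a mollifier of radius less than $r_0/2$. Evaluating at $\zeta=0$ gives $B_\kappa[\log\tilde H](p,L)\le c$. The function $\tilde H$ does not depend on $(p,L)$, and $\log \tilde H$ can be cut off away from $M$. ∎

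## 3. Proof of Theorem 1.4

We may assume $\mathcal N\ne\emptyset$. Fix $m>1$ such that
$$\gamma:=10n(m+1)<\kappa_\sigma ,$$
and fix $\kappa\in(\gamma,\kappa_\sigma)$. By (2.6) we can choose $\rho$ so that
$$\sigma b+\kappa|a|^2<0\quad\text{on }\mathcal N.\tag{3.1}$$
Fix also $0<\eta<DF(\Omega)$ and a defining function $\rho_0$ for which $\phi=-(-\rho_0)^\eta$ is psh in $\Omega$ near $M$. Put $k=m\eta$. Our aim is to prove
$$\kappa_{-\sigma}\ge k.\tag{3.2}$$
The theorem then follows by letting $\eta\to DF(\Omega)$ and $m\to\frac{\kappa_\sigma}{10n}-1$.

### 3.1. Two plurisubharmonic barriers

**Lemma 3.1.** *Let $K\subset M\times\mathbb C^n$ be compact, let $f$ be smooth and real near $K$, and let $c\in\{0,1\}$. Suppose $\mathcal Hf(Z)>c|Zf|^2$ for all nonzero null directions at points of $K$. Then, for suitable constants $A_1,A_2$, the function $f+A_1\rho+A_2\rho^2$ satisfies the same inequality for all $Z\neq0$ near $K$.*

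*Proof.* Write $Z=(X,Y)$. If $X\rho=0$, then adding $A_1\rho$ leaves $Zf$ unchanged and adds $A_1\mathcal H\rho(X)$ to the Levi form. This term is nonnegative and vanishes only in null directions. By compactness, for large $A_1$ the inequality holds on $K$ whenever $X\rho=0$ and $Z\neq0$. On $K$, adding $A_2\rho^2$ leaves first derivatives unchanged and adds $2A_2|X\rho|^2$ to the Levi form. Now take $A_2$ large. ∎

For $0<\tau<1$, $R>0$ and a small $d>0$, let
$$\Sigma(\tau,R)=\{(z,v):|\rho(z)|\le d,\ w\ne0,\ |s|\le\tau,\ \chi\le R\}.$$
This set is compact modulo dilations of $v$, and $|v|\asymp e^t$ on it. The functions to which we apply Lemma 3.1 change only by constants under dilations. It therefore suffices to apply the lemma on the slice $|v|=1$.

**Lemma 3.2.** *There is $\tau\in(0,1)$ with the following property. For every $R\ge1$ there are $R_1>2R+1$, $d>0$, $\varepsilon_1>0$ and smooth functions $\Psi,V$ near $\Sigma:=\Sigma(\tau,R_1)$ such that, on $\Sigma$:*

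1. *$\Psi$ is dilation invariant and $\Psi\ge-2$. Moreover $\Psi\le-\frac14$ on $\Sigma(\tau/4,2R+1)$, and $\Psi>0$ where $|s|=\tau$ or $\chi=R_1$.*
2. *$\Psi$ and $\Psi\pm\varepsilon_1t$ are strictly psh.*
3. *$V$ is negative and strictly psh, and $|V|\asymp e^{\sigma\gamma t}$.*

*Proof.* Put $A=\frac{\kappa}{\kappa-\gamma}(\gamma+2)^2$ and $\tau=1/A$.

**Step 1: construction of $\Psi$.** Let
$$\Psi_0=4s^2/\tau^2+\varepsilon_2|z|^2+\varepsilon_3\chi-1 .$$
By (2.1), in a null direction $Z=(L,Y)$,
$$\mathcal H\Psi_0(Z)\ge 8\tau^{-2}|Zs|^2+(\varepsilon_2-C\varepsilon_3)|L|^2+\varepsilon_3\mathcal H(\log|v|^2)(Y).$$
Choose $\varepsilon_2>0$ with $\varepsilon_2|z|^2\le\frac18$ on $M$. Then choose $\varepsilon_3>0$ with $C\varepsilon_3<\varepsilon_2$ and $\varepsilon_3(2R+1)\le\frac18$.

The right side can vanish only if $L=0$, $Zs=0$ and $Y\in\mathbb Cv$. When $L=0$, the condition $Zs=0$ means $\rho_jY^j=0$. Since $w\neq0$, this forces $Y=0$. So $\mathcal H\Psi_0>0$ in nonzero null directions.

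Set $R_1=2/\varepsilon_3$. Over $M$ we have $\Psi_0\ge-1$ everywhere, $\Psi_0\le-\frac12$ on $\Sigma(\tau/4,2R+1)$, and $\Psi_0\ge1$ where $|s|=\tau$ or $\chi=R_1$. Let $\Psi$ be obtained from $\Psi_0$ by Lemma 3.1 with $c=0$. Statements 1 and 2 hold once $d$ and $\varepsilon_1$ are small.

**Step 2: construction of $V$.** Let $\Theta_0=-\sigma\gamma t+As^2$. For $|s|\le\tau$ and a null direction $Z$, (2.1) gives
$$\mathcal H\Theta_0(Z)=-\sigma\gamma b+2A|Zs|^2,$$
$$|Z\Theta_0|^2\le\big(\gamma|a|+(\gamma+2)|Zs|\big)^2\le\gamma\kappa|a|^2+A|Zs|^2 .$$
By (3.1), the form $Q_0=\mathcal H\Theta_0(Z)-|Z\Theta_0|^2$ is nonnegative. It vanishes only if $L=0$ and $\rho_jY^j=0$. For such $Z\ne0$ we have $Z\Theta_0=0$ and $\mathcal H\chi(Z)=\mathcal H(\log|v|^2)(Y)>0$.

The corresponding form for $\Theta_0+\varepsilon\chi$ is
$$Q_0+\varepsilon\big(\mathcal H\chi(Z)-2\operatorname{Re}(Z\chi\,\overline{Z\Theta_0})\big)-\varepsilon^2|Z\chi|^2 .$$
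By compactness, for small $\varepsilon>0$ it is positive in all nonzero null directions at points of $\Sigma$ over $M$. Apply Lemma 3.1 with $c=1$ and decrease $d$. This gives a function $\Theta=-\sigma\gamma t+O(1)$ with $\mathcal H\Theta(Z)>|Z\Theta|^2$ on $\Sigma$ for all $Z\neq0$. Take $V=-e^{-\Theta}$. ∎

We decrease $d$ further so that $\phi$ is psh on $\{-d<\rho<0\}$.

### 3.2. A decay estimate for the degenerate Monge–Ampère equation

We use the Bedford–Taylor theory [BT] and the following inequality.

**Lemma 3.3** (Błocki [B1]). *Let $G\subset\mathbb C^q$ be bounded and open. Let $u\le\tilde u$ be bounded psh functions on $G$ that agree outside a compact subset. Let $g_1,\dots,g_q\le0$ be bounded psh functions on $G$. Then*
$$\int_G(\tilde u-u)^q\,dd^cg_1\wedge\dots\wedge dd^cg_q\le q!\,\prod_{j<q}\|g_j\|_\infty\int_G|g_q|\,(dd^cu)^q .$$

No pseudoconvexity of $G$ is needed here. The inequality follows from $q$ integrations by parts, using $dd^c(\tilde u-u)^j\ge-j(\tilde u-u)^{j-1}dd^cu$.

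For $p$ near $M$, $R\ge1$ and $\ell>0$, let
$$K_p=\{v:\ w(p,v)\neq0,\ |t|\le\ell,\ |s|\le\tau/8,\ \chi\le2R\},\qquad \mathcal K=\{(p,v):p\in M,\ v\in K_p\}.$$
The next proposition provides a function that decays in the direction in which $|V|$ grows.

**Proposition 3.4.** *For each $R\ge1$ there is a constant $C$ such that the following holds for all large $\ell$. There is a smooth function $W$ near $\mathcal K$ such that $-W$ is psh and, on $\mathcal K$,*
$$W\ge e^{-k\ell},\qquad W\ge1\ \text{ where }\sigma t=-\ell,\qquad W\le Ce^{-k\ell}\ \text{ where }t=0 .\tag{3.3}$$

*Proof.* All constants in this proof are independent of $\ell$, except $C_\ell$.

**Step 1: the open set.** With $\Psi$ from Lemma 3.2, put
$$\Xi=\Psi+\varepsilon_1\max\{0,|t|-\ell-1\},\qquad G=\{(z,v)\in\Sigma:\ -d<\rho(z)<0,\ \Xi<0\}.$$
The function $\Xi$ is a maximum of three psh functions. By Lemma 3.2, $G$ is a bounded open subset of $\mathbb C^{2n}$. At each point of $\partial G$ we have $\Xi=0$, $\rho=0$ or $\rho=-d$.

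Set $\lambda=e^{-m\ell}$ and $P(p,v)=(p+\lambda v,v)$. On $\mathcal K$ we have $\lambda|v|\le Ce^{-(m-1)\ell}$, which tends to zero as $\ell\to\infty$. Hence
$$-\rho(p+\lambda v)=2\lambda\operatorname{Re}w(p,v)+O(\lambda^2|v|^2)\asymp\lambda e^{t(p,v)} .$$
Let $r=c\,e^{-(m+1)\ell}$ with a small constant $c>0$, and let $(p,v)\in\mathcal K$. On the ball $B_{4r}(P(p,v))$ we still have $-\rho\asymp\lambda e^{t(p,v)}$. On this ball, $t,s,\chi$ differ from their values at $(p,v)$ by $o(1)$, uniformly as $\ell\to\infty$. So for large $\ell$,
$$B_{4r}(P(p,v))\subset G\quad\text{for all }(p,v)\in\mathcal K.\tag{3.4}$$

**Step 2: the extremal function.** Let $E\Subset G$ be the union of the balls $B_r(P(p,v))$ over all $(p,v)\in\mathcal K$ with $\sigma t=-\ell$. Define
$$U=\sup\{u:\ u\text{ psh on }G,\ u\le0\text{ on }G,\ u\le-1\text{ on }E\}.$$
Since $E$ is open, $U$ is psh, $-1\le U\le0$, and $U=-1$ on $E$. Moreover $(dd^cU)^{2n}=0$ on $G\setminus\overline E$.

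The set $\overline E$ lies in $\{|z|\le C,\ |v|\le Ce^\ell\}$. It can therefore be covered by $Ce^{2n\ell}r^{-4n}$ balls of radius $r$ centred in $\overline E$. By (3.4), the doubled balls lie in $G$. By the Chern–Levine–Nirenberg inequality and scaling, each ball carries mass at most $C$ for $(dd^cU)^{2n}$. Since $|V|\le Ce^{-\gamma\ell}$ on $\overline E$,
$$\int_G|V|\,(dd^cU)^{2n}\le Ce^{(2n-\gamma)\ell}r^{-4n}.\tag{3.5}$$

**Step 3: comparison with $\phi$.** Choose $C_1$ so that $C_1\phi\le-1$ on $\{\rho=-d\}$. Put
$$\varphi=C_1\phi-\lambda,\qquad f=\max\{U,\varphi\}-U .$$
We claim that $f$ has compact support in $G$.

Near boundary points with $\rho=-d$, we have $\varphi<-1\le U$. For the other boundary points, note that $C_\ell\max\{\Xi,\phi\}$ competes in the definition of $U$ when $C_\ell$ is large. So $U\to0$ at boundary points where $\Xi=0$ or $\rho=0$, whereas $\varphi\le-\lambda$. This proves the claim.

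Apply Lemma 3.3 with $q=2n$, $u=U$, $\tilde u=\max\{U,\varphi\}$, $g_1=\dots=g_{2n-1}=\Psi$ and $g_{2n}=V$. Recall that $-2\le\Psi<0$ on $G$. Together with (3.5), we obtain
$$\int_Gf^{2n}\,(dd^c\Psi)^{2n-1}\wedge dd^cV\le Ce^{(2n-\gamma)\ell}r^{-4n}.$$

Now let $(p,v)\in\mathcal K$ with $t=0$, and let $B=B_r(P(p,v))$. This ball lies in the fixed compact set $\Sigma\cap\{|t|\le1\}$, on which $\Psi$ and $V$ are strictly psh. Hence
$$\frac1{|B|}\int_Bf^{2n}\le Ce^{(2n-\gamma)\ell}r^{-8n}\le Ce^{[2n-10n(m+1)+8n(m+1)]\ell}=Ce^{-2nm\ell}.$$
On $B$ we also have $|\varphi|\le C\lambda^\eta=Ce^{-k\ell}$. Since $-U\le f-\varphi$ and $k<m$, Hölder's inequality gives
$$\frac1{|B|}\int_B|U|\le Ce^{-k\ell}.\tag{3.6}$$

**Step 4: conclusion.** Let $U_r$ be the convolution of $U$ with a standard mollifier of radius $r$, and set
$$W=e^{-k\ell}-U_r\circ P .$$
By (3.4), $W$ is defined and smooth near $\mathcal K$. The map $P$ is complex linear, so $-W$ is psh. The three bounds in (3.3) follow from $U\le0$, from $U=-1$ on $E$, and from (3.6). ∎

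### 3.3. Construction of a viscosity solution

We now prove (3.2). Fix $k'\in(0,k)$ and $\theta\in(0,1)$, and put $\kappa'=-\sigma k'$. It suffices to show that $\Lambda(\theta\kappa')<0$.

Take $\mu$ from Lemma 2.2 and $C_0$ from Lemma 2.1. Choose $\varepsilon\in(0,1]$ with $\varepsilon C_0\le\mu/4$, and let $R=2/\varepsilon$. For this $R$ and a large $\ell$, take $W$ from Proposition 3.4. With a large constant $A'$ depending on $\ell$, define
$$F=\log W-\kappa't+A's^2+\varepsilon\chi,\qquad K'_p=\{v\in K_p:\chi\le R\}.$$

**Step 1: for $p\in M$, every minimiser of $F(p,\cdot)$ on $K'_p$ is an interior point.** At $v=-N(p)$ we have $t=s=\chi=0$. So by (3.3), the minimum is at most $-k\ell+C$, with $C$ independent of $\ell$. Also by (3.3),
$$F\ge-k'\ell\ \text{ where }\sigma t=-\ell,\qquad F\ge-k\ell+k'\ell\ \text{ where }\sigma t=\ell .$$
We fix $\ell$ so large that both lower bounds exceed $-k\ell+C$. We then fix $A'$ so large that $F>-k\ell+C$ where $|s|=\tau/8$.

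It remains to exclude $\chi(p,v)=R$. Write such a $v$ as $v_0+\zeta_1\xi$, where $v_0=-w(p,v)N$, $\xi\in T^{1,0}_pM$, $|\xi|=|v_0|$ and $\zeta_1=(e^R-1)^{1/2}>1$. On the line $v_0+\zeta\xi$, the function $w$ is constant and $\chi=\log(1+|\zeta|^2)$. So the disc $|\zeta|\le\zeta_1^2$ lies in $K_p$, and $W$ is positive and superharmonic on it.

Let $v'$ minimise $W$ on the circle $|\zeta|=1$. On the annulus $1\le|\zeta|\le\zeta_1^2$, the minimum principle gives
$$W\ge W(p,v')\Big(1-\frac{\log|\zeta|}{2\log\zeta_1}\Big).$$
In particular $W(p,v)\ge\frac12W(p,v')$. Therefore
$$F(p,v)-F(p,v')\ge-\log2+\varepsilon(R-\log2)\ge2-2\log2>0 .$$
Since $v'\in K'_p$, the point $v$ is not a minimiser.

**Step 2: a differential inequality.** Let $(p,L)\in\mathcal N$ and $v\in K_p$, and take $Z=(L,Y(p,v,L))$ as in (2.2). By Lemma 2.1, $Zs=\mathcal Hs(Z)=0$, $Zt=a$ and $\mathcal Ht(Z)=b$. Thus
$$ZF=Z\log W-\kappa'a+\varepsilon Z\chi,\qquad \mathcal HF(Z)=\mathcal H(\log W)(Z)-\kappa'b+\varepsilon\mathcal H\chi(Z).$$
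Since $-W$ is psh, $\mathcal H(\log W)(Z)\le-|Z\log W|^2$. It follows that
$$\mathcal HF(Z)+\kappa'b+|ZF+\kappa'a-\varepsilon Z\chi|^2\le\varepsilon C_0\le\mu/4,\qquad|\varepsilon Z\chi|\le\mu/4 .$$
Put $\tilde F(z,v)=\theta F(z,v)-\mu|z|^2$. By Lemma 2.2, the function
$$g(\zeta)=\tilde F\big(p'+\zeta L,\ v+\zeta Y(p,v,L)\big)\tag{3.7}$$
satisfies $B_{\theta\kappa'}(g;p,L)\le-\mu/2$ when $p'=p$. By continuity and compactness, there is $r_0>0$ such that
$$B_{\theta\kappa'}(g;p,L)\le-\mu/4\quad\text{for all }(p,L)\in\mathcal N,\ |p'-p|<r_0,\ v\in K'_{p'}.\tag{3.8}$$

**Step 3: passing to the minimum.** For $p'$ near $M$ define
$$h(p')=\min_{v\in K'_{p'}}\tilde F(p',v).$$
The compact sets $K'_{p'}$ vary continuously with $p'$, so $h$ is continuous. By Step 1 and compactness, after decreasing $r_0$, all minimisers are interior points whenever $\operatorname{dist}(p',M)<r_0$.

Let $v$ be a minimiser at such a point $p'$. Then $v+\zeta Y(p,v,L)\in K'_{p'+\zeta L}$ for small $\zeta$. So the function (3.7) touches $h(p'+\zeta L)$ from above at $\zeta=0$. By (3.8), $B_{\theta\kappa'}[h]\le-\mu/4$ in the viscosity sense.

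Proposition 2.4 now gives $\Lambda(\theta\kappa')<0$. This proves (3.2), and with it Theorem 1.4. ∎

## 4. Proofs of Theorem 1.1 and the applications

*Proof of Theorem 1.1.* Since $DF(\Omega)>0$, Theorem 1.4 shows that $\kappa_+=\infty$ if and only if $\kappa_-=\infty$. By Proposition 1.3, this is the first statement.

For the second, we may assume that $\delta=1-DF(\Omega)$ lies in $(0,\frac1{25n}]$. Then $DF(\Omega)\ge0.98$ and $\kappa_+=DF(\Omega)/\delta>20n$. Using Theorem 1.4 and $2\le0.08/(n\delta)$, we get
$$\kappa_--1\ge\frac{DF(\Omega)^2}{10n\delta}-2\ge\frac{0.096-0.08}{n\delta}\ge\frac1{64n\delta}.$$
Hence $S(\Omega)=1+1/(\kappa_--1)\le1+64n\delta$. ∎

*Proof of Corollary 1.5.* By Theorem 1.1, there is a defining function $\rho$ such that $\Omega_\varepsilon=\{\rho<\varepsilon\}$ is pseudoconvex for all small $\varepsilon>0$. Extend the given function to $f\in C^\infty_c(\mathbb C^n)$. Then $\bar\partial f$ vanishes to infinite order on $\overline\Omega$. So each of its derivatives is $O(\varepsilon^j)$ on $\Omega_\varepsilon$, for every $j$.

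Hörmander's $L^2$ estimate gives $u_\varepsilon$ with $\bar\partial u_\varepsilon=\bar\partial f$ on $\Omega_\varepsilon$ and $\|u_\varepsilon\|_{L^2(\Omega_\varepsilon)}=O(\varepsilon^j)$ for every $j$. Interior estimates on balls of radius $c\varepsilon$ show that $u_\varepsilon\to0$ in $C^\infty(\overline\Omega)$. The functions $f-u_\varepsilon$ are the required approximants. ∎

*Proof of Corollary 1.6.* By Theorem 1.1, $DF(\Omega)=1$. Liu & Straube [LS, Corollary 2] proved that on a smooth bounded pseudoconvex domain in $\mathbb C^2$ with $DF(\Omega)=1$, both operators are continuous in all Sobolev norms of nonnegative order. ∎

## Appendix A. A characterisation of the two indices

*Proof of Proposition 1.3.* Let $\eta>0$ with $\eta\ne1$, and put $\kappa=\eta/(1-\eta)$. We work on the side of $M$ where $(\eta-1)\rho>0$. There, the Levi form of $-(-\rho)^\eta$ (if $\eta<1$) or of $\rho^\eta$ (if $\eta>1$) is a positive multiple of
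$$Q(z,X)=\mathcal H\rho(X)+(\eta-1)|X\rho|^2/\rho .$$
By (2.6) and Lemma 2.2, it suffices to prove the following two statements.

(i) If $Q\ge0$ near $M$, then $\kappa(b+\kappa|a|^2)\le0$ on $\mathcal N$.

(ii) If $\kappa(b+\kappa|a|^2)<0$ on $\mathcal N$, then $Q$ is positive definite near $M$.

Write $z=p+\frac y2N(p)$ with $p\in M$ and $y\in\mathbb R$. Then $\rho(z)=y+O(y^2)$, and $y$ and $\kappa$ have opposite signs. Write a bounded vector as $X=L+\nu N(p)$ with $L\in T^{1,0}_pM$, and put $c=\rho_{jk}N^jL^k$. Taylor expansion at $p$ gives
$$X\rho(z)=\nu+\tfrac y2(a+c)+O(y^2+|\nu y|),\tag{A.1}$$
$$\mathcal H\rho_z(X)=\mathcal H\rho_p(L)+2\operatorname{Re}(\nu\bar a)+y\operatorname{Re}(\rho_{jk\bar l}N^jL^k\overline{L^l})+O(y^2+|\nu|^2).\tag{A.2}$$
If $\nu=O(y)$, then with $x=\nu/y+\frac12(a+c)$ these yield
$$Q=\mathcal H\rho_p(L)+y\big[(\eta-1)|x|^2+2\operatorname{Re}(x\bar a)-|a|^2+b\big]+O(y^2).\tag{A.3}$$
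Since $y(\eta-1)>0$, the middle term is smallest at $x=a/(1-\eta)$, where it equals $y(b+\kappa|a|^2)$. Taking $L\in\mathcal N_p$ and this value of $x$, and letting $y\to0$, proves (i).

For (ii), suppose that $Q(z,X)\le0$ along a sequence with $y\to0$ and $|X|=1$. By (A.2) and pseudoconvexity, $\mathcal H\rho_z(X)\ge-C(|\nu|+|y|)$. Hence $|X\rho|^2\le C|y|(|\nu|+|y|)$, and (A.1) gives $\nu=O(y)$.

By (A.3), $\mathcal H\rho_p(L)=O(y)$. So a subsequence of $(p,L)$ converges to a point of $\mathcal N$. Using (A.3) again,
$$0\ge Q/|y|\ge-\operatorname{sgn}(\kappa)\,(b+\kappa|a|^2)+O(y).$$
Along the subsequence the right side has a positive limit, a contradiction. ∎

## References

[AH] M. Abdulsahib and P. S. Harrington, *Hartogs domains and the Diederich–Fornæss index*, arXiv:1809.02662.

[AY] M. Adachi and J. Yum, *Diederich–Fornæss and Steinness indices for abstract CR manifolds*, arXiv:2003.01330.

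[BF] E. Bedford and J. E. Fornæss, *Domains with pseudoconvex neighborhood systems*, Invent. Math. 47 (1978).

[BT] E. Bedford and B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).

[B1] Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).

[B2] Z. Błocki, *The Bergman metric and the pluricomplex Green function*, Trans. Amer. Math. Soc. 357 (2005).

[Ch] B.-Y. Chen, *Bergman kernel and hyperconvexity index*, Anal. PDE 10 (2017).

[Či] E. M. Čirka, *Approximation by holomorphic functions on smooth manifolds in $\mathbb C^n$*, Mat. Sb. 78 (1969).

[DF1] K. Diederich and J. E. Fornæss, *Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions*, Invent. Math. 39 (1977).

[DF2] K. Diederich and J. E. Fornæss, *Pseudoconvex domains: an example with nontrivial Nebenhülle*, Math. Ann. 225 (1977).

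[DN] J. A. J. Duncan and L. Nguyen, *Differential inclusions for the Schouten tensor and nonlinear eigenvalue problems in conformal geometry*, arXiv preprint (2022).

[FH] J. E. Fornæss and A.-K. Herbig, *A note on plurisubharmonic defining functions in $\mathbb C^n$*, Math. Ann. 342 (2008).

[Ha] P. S. Harrington, *On competing definitions for the Diederich–Fornæss index*, arXiv:1907.03689.

[He] G. Herbort, *The pluricomplex Green function on pseudoconvex domains with a smooth boundary*, Internat. J. Math. 11 (2000).

[L] B. Liu, *The Diederich–Fornæss index I: for domains of non-trivial index*, Adv. Math. 353 (2019).

[LS] B. Liu and E. J. Straube, *Diederich–Fornæss index and global regularity in the $\bar\partial$-Neumann problem: domains with comparable Levi eigenvalues*, arXiv:2207.14197.

[Si] N. Sibony, *Une classe de domaines pseudoconvexes*, Duke Math. J. 55 (1987).

[Y1] J. Yum, *On the Steinness index*, J. Geom. Anal. 29 (2019).

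[Y2] J. Yum, *CR-invariance of the Steinness index*, Math. Ann. 381 (2021).
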